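\documentclass[11pt]{article}

\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm,cite,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Lim}{\mathcal{L}}
\newcommand{\Dens}{\mathcal{D}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\tow}{\operatorname{tow}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\ACA}{\mathsf{ACA}_0}

\title{The Order Type of the Densities of Minor-Closed Graph Families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The limiting densities of minor-closed families of simple graphs form a closed well-ordered set of real numbers. Eppstein showed that its order type is at least $\omega^\omega$ and asked whether this bound is tight. We prove that the order type is exactly $\varepsilon_0$, the limit of the ordinals $\omega,\omega^\omega,\omega^{\omega^\omega},\dots$. Order type $\omega^\omega$ is already reached below $7/2$, which is a cluster point of every finite order. The lower bound comes from a recursive construction of trees of cliques. For the upper bound we give a new proof that the densities are well-ordered, based on the flat wall theorem and elementary enough for Gentzen's ordinal bound to apply to it.
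\end{abstract}

\section{Introduction}

Disjoint unions of paths on one, two, three, or four vertices have $0$, $1/2$, $2/3$, or $3/4$ edges per vertex. These numbers begin a sequence of order type $\omega$, and below $1$ no other leading coefficient can occur in the edge bound for a minor-closed family. Between $1$ and $2$ there are infinitely many such sequences, one after another, so the coefficients below $2$ have order type $\omega^2$. Does each further unit of density contribute just one more factor of $\omega$?

All graphs in this paper are finite and simple. The \emph{density} of a graph is its number of edges divided by its number of vertices. A graph is \emph{density-minimal} if all its proper minors have smaller density. The \emph{limiting density} of a minor-closed family is the upper limit, as $n\to\infty$, of the largest density of an $n$-vertex member. Let $\Lim$ be the set of limiting densities of infinite minor-closed families other than the family of all graphs, and let $\Dens$ be the set of densities of density-minimal graphs. Eppstein~\cite{Epp} proved that $\Lim$ is countable and well-ordered, and that it is the closure of $\Dens$. Call the cluster points of $\Lim$ \emph{order-$1$} cluster points, and call the cluster points of the order-$i$ cluster points \emph{order-$(i+1)$} cluster points. Eppstein also proved that each positive integer $i$ is an order-$i$ cluster point, so that $\Lim$ has order type at least $\omega^\omega$. He asked whether $i$ is the smallest order-$i$ cluster point, and whether $\omega^\omega$ is the exact order type.

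We answer both questions in the negative. The number $5/2$ is an order-$3$ cluster point, and $7/2$ is a cluster point of every finite order (Theorem~\ref{thm:cluster}). Write $\tow(1)=\omega$ and $\tow(r+1)=\omega^{\tow(r)}$, and let $\varepsilon_0$ be the supremum of these ordinals. Our main result is that the order type of $\Lim$ is exactly $\varepsilon_0$ (Theorem~\ref{thm:main}).

For the lower bound we glue cliques together in the pattern of a tree, along intersections of $r+1$ different sizes. Each additional size exponentiates the order type of the densities that we can reach. For the upper bound we show that, for each real $\lambda$, the minor-minimal graphs of density greater than $\lambda$ have bounded size. This fact also follows from the Robertson--Seymour theorem, but our proof uses much weaker principles. For $\lambda$ in any fixed bounded interval it can be carried out in the axiom system $\ACA$, and a classical theorem of proof theory then bounds the order type.

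\section{Related work}

\subsection{The set of limiting densities}

Eppstein~\cite{Epp} listed the members of $\Lim$ below $3/2$. McDiarmid and Przykucki~\cite{McDPrz} extended the list to $2$, showing in particular that the cluster points below $2$ are the numbers $2-1/i$. They also showed that the gap in $\Lim$ above $x$ has length $O(x^{-2})$, and that subtracting one from a cluster point need not give a member of $\Lim$. Kapadia and Norin~\cite{KapNor} proved that every member of $\Lim$ is rational, and that each limiting density is attained by a subfamily of bounded pathwidth. Kominatos, Mahmoud, and Thilikos~\cite{KomMahThi} determined, for each $\delta<3/2$, the minimal families of limiting density greater than $\delta$. We know of no earlier improvement to the lower bound $\omega^\omega$, and no earlier upper bound on the order type of $\Lim$.

\subsection{Ordinals from trees and from rational numbers}

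Friedman, Robertson, and Seymour~\cite{FriRobSey} related graph minors to embeddings of labeled trees that obey a gap condition, with the labels corresponding to the sizes of separators. The visibility condition in Section~\ref{sec:towers} is modeled on this idea. Another naturally defined set of rationals with order type $\varepsilon_0$ is the set of fusible numbers, studied by Erickson, Nivasch, and Xu~\cite{EriNivXu}. We do not use their results.

\subsection{Highly connected sets and flat walls}

Our upper bound relies on three results about finite graphs: the necklace theorem of Geelen and Joeris~\cite{GeeJoe}, the flat wall theorem of Robertson and Seymour~\cite{GM13} in the form given by Kawarabayashi, Thomas, and Wollan~\cite{KawThoWol}, and the two paths theorem~\cite{Sey,Tho}. They are stated in Section~\ref{sec:walls}. We also use several standard techniques: uncrossing as in~\cite{GM10}, the exchange argument for lean tree-decompositions~\cite{BelDie}, and Tutte's method of rerouting a path to remove its bridges~\cite{Tut}.

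\section{Trees of cliques}
\label{sec:cliques}

Given a real number $\lambda$, define the \emph{gain} of a graph $G$ to be $|E(G)|-\lambda|V(G)|$. Suppose that a nonempty graph has gain zero and has no minor of positive gain. Then a minimal nonempty minor of gain zero is density-minimal, so $\lambda\in\Dens\subseteq\Lim$. All our limiting densities will be obtained in this way.

\subsection{Minors of trees of cliques}

A \emph{tree of cliques} is a connected graph with a rooted tree-decomposition in which every bag is a clique. The intersection of a non-root bag with its parent is its \emph{top face}, and is also a \emph{face} of the parent. A \emph{branch} consists of a non-root bag and all its descendants.

Let $\Phi(n)=\lambda n-\binom n2$. A bag with $b$ vertices, $a$ of which are in its top face, has \emph{cost}
$$\Phi(b)-\Phi(a)=\sum_{j=a}^{b-1}(\lambda-j).$$
The \emph{gain} $g(T)$ of a branch $T$ is minus the total cost of its bags. If the root bag has $a$ vertices, the gain of the whole graph is $-\Phi(a)$ plus the gains of the branches attached to the root.

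Now suppose that the vertices are partitioned into connected sets, which we call \emph{classes}. We define the \emph{score} of a branch in the same way as its gain, except that for each bag, $b$ and $a$ count the classes that meet the bag and its top face.

\begin{lemma}
\label{lem:score}
For every nonempty minor of a tree of cliques there is a partition into classes such that the gain of the minor is at most $-\Phi(a)$ plus the scores of the branches attached to the root. Here $a$ is the number of classes that meet the root bag.
\end{lemma}

\begin{proof}
Extend the branch sets of the minor to a partition of all the vertices into connected classes. The bags that meet a class form a subtree, as do the bags that meet both of two adjacent classes. Count each class and each adjacent pair at the highest bag of its subtree. A non-root bag that meets $b$ classes, $a$ of them in its top face, accounts for exactly $b-a$ classes and at most $\binom b2-\binom a2$ pairs. Summing over the bags, including the root, gives the bound.
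\end{proof}

\subsection{Templates and thresholds}

A \emph{template} is a branch in which one or more sub-branches have been replaced by holes. A single hole also counts as a template. We write $T(X)$ for the result of filling every hole of $T$ with a copy of $X$.

Gains are affine functions of $\lambda$. We will let $\lambda$ range over a compact interval $I$, and inequalities between affine functions will be understood to hold at every point of $I$. Fix an affine function $\tau$, the \emph{target}. If $T$ has $\nu$ holes, there is an affine function $y_T$, the \emph{threshold} of $T$, such that
$$g(T(X))=\tau+\nu\,(g(X)-y_T).$$
The threshold of a single hole is $\tau$. Our constructions use templates $C$ for which $g(C(X))=g(X)+mK(g(X)-x)$, where $m$ and $K$ are positive integers and $x$ is affine. If $T$ has threshold $y$, the template $X\mapsto T(C(X))$ has threshold
\begin{equation}
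\label{eq:average}
\frac{y+mKx}{1+mK}.
\end{equation}
Repeating this averaging operation exponentiates order types.

\begin{lemma}
\label{lem:exp}
Let $\alpha\ge 1$ be a countable ordinal. For $1\le\beta\le\alpha$ let $K_\beta$ be a positive integer and $x_\beta<\tau$ an affine function, with $x_\beta$ strictly decreasing in $\beta$. Let $S$ be a set of affine functions containing $\tau$. Suppose that, whenever $y\in S$ and $y>x_\beta$, the set $S$ contains $(y+mK_\beta x_\beta)/(1+mK_\beta)$ for every positive integer $m$. Then $S$ contains a strictly decreasing sequence of length $\omega^\alpha$.
\end{lemma}

\begin{proof}
Let $\Sigma_0$ be the one-term sequence $\tau$. For $\beta\ge1$ we construct, by induction, a decreasing sequence $\Sigma_\beta$ in $S$ of length $\omega^\beta$ whose terms $y$ satisfy $x_\beta<y\le\tau$. Choose ordinals $\gamma_1,\gamma_2,\ldots<\beta$ with $\omega^{\gamma_1}+\omega^{\gamma_2}+\cdots=\omega^\beta$. Because $I$ is compact, there are constants $\eta_i>0$ such that all terms of $\Sigma_{\gamma_i}$ are at least $x_\beta+\eta_i$. Averaging with $x_\beta$, using the multiplier $m_i$, maps $\Sigma_{\gamma_i}$ to a decreasing sequence in $S$ that lies between
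$$x_\beta+\frac{\eta_i}{1+m_iK_\beta}\quad\text{and}\quad x_\beta+\frac{\tau-x_\beta}{1+m_iK_\beta}.$$
If the numbers $m_i$ grow quickly enough, each of these sequences lies below the previous one. Their concatenation is $\Sigma_\beta$.
\end{proof}

To turn thresholds into densities, we fill the holes with a fixed $X$ whose gain is above every threshold at the left end of $I$ and below every threshold at the right end. Then each equation $g(X)=y_T$ has a unique solution $\lambda\in I$, and smaller thresholds give larger solutions.

\subsection{Two small examples}

Let $d\in\{2,3\}$, let $d+1/3\le\lambda\le d+1/2$, and put $\epsilon=2d+1-2\lambda$. A \emph{gadget} on a $d$-vertex clique is one of the following:
\begin{itemize}
\item A \emph{bunch} $B_n$, consisting of $n$ bags $K_{d+2}$ that have the clique as their common top face. We treat it as a single branch, of gain $n\epsilon$.
\item A bag $K_{d+1}$ with the clique as its top face, and with a gadget on each of its other $d$-vertex subsets. This bag costs $\lambda-d$.
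\end{itemize}
A gadget is \emph{good} if its gain lies in $[0,2/3]$ and every gadget inside it is good and has no larger gain.

\begin{lemma}
\label{lem:good}
The score of a good gadget is at most its gain, and is at most zero if its top face meets fewer than $d$ classes.
\end{lemma}

\begin{proof}
A bag $K_{d+2}$ whose top face meets $d$ classes scores $0$, $d-\lambda$, or $\epsilon$. If its top face meets fewer classes, its score is a sum of terms $j-\lambda$ with $j\le d$. This proves the lemma for bunches.

For a bag $K_{d+1}$ we use induction. The claim is immediate if the bag meets $d+1$ classes or fewer than $d$ classes. If it meets $d$ classes, exactly two of its faces meet $d$ classes. When the top face is one of them, the score is at most the gain of a single child. Otherwise the score is at most $2\cdot\frac23-(\lambda-d+1)\le0$.
\end{proof}

\begin{lemma}
\label{lem:small}
Every interval $(7/2-\delta,7/2)$ with $\delta>0$ contains, for every $i$, an increasing sequence in $\Dens$ of length $\omega^i$. Every interval $(5/2-\delta,5/2)$ contains one of length $\omega^2$.
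\end{lemma}

\begin{proof}
Fix $i\ge1$ and a large integer $M\ge10i$, and let $I$ be the interval on which $1/3\le M\epsilon\le2/3$. As $M$ grows, $I$ approaches $d+1/2$ from below.

First let $d=3$ and $\tau=(\lambda-1)/4$, so that $1/2<\tau<2/3$. Attach twelve copies of a good gadget of gain $\tau$ to a root triangle. The resulting graph has gain zero, and by Lemmas \ref{lem:score} and~\ref{lem:good} it has no minor of positive gain.

For $1\le n\le i$ let $x_n=\lambda-3-n\epsilon$. Then $\tau>x_1>\dots>x_i>1/3>i\epsilon$. Form $C_{n,m}(X)$ by starting from $X$ and, $m$ times, replacing the current gadget $Z$ by a bag $K_4$ carrying $Z$, $X$, and $B_n$. Each replacement adds $g(X)-x_n$ to the gain. Consider the templates obtained from a single hole by repeatedly passing from $T$ to $T(C_{n,m}(\cdot))$, where $y_T>x_n$. By~\eqref{eq:average}, their thresholds lie strictly between $1/3$ and $2/3$. If $X$ is good and $g(X)=y_T$, then $T(X)$ is good and has gain $\tau$; this follows by induction, because every replacement increases the gain. Lemma~\ref{lem:exp} gives a decreasing sequence of thresholds of length $\omega^i$. Taking $X=B_M$ turns it into an increasing sequence in $\Dens\cap I$.

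Now let $d=2$. For $p\ge5$, attach $p$ two-vertex bags to a one-vertex root, and attach three copies of a good gadget to each of these bags. The graph has gain zero when the gadget has gain $\tau_p=(\lambda-1+\lambda/p)/3$, and then Lemmas \ref{lem:score} and~\ref{lem:good} show that no minor has positive gain. Let $x=\lambda-2$. The targets $\tau_p$ decrease with $p$ and satisfy $1/3<x<x+\epsilon/3<\tau_p\le2/3$. Form $C_m(X)$ as before, using triangles that carry $Z$ and $X$. Its threshold for the target $\tau_p$ is $(\tau_p+mx)/(1+m)$. Letting $p$ vary, for each $m$ in a quickly growing sequence, gives a decreasing sequence of thresholds of length $\omega^2$. We again take $X=B_M$.
\end{proof}

\section{Towers of exponentials}
\label{sec:towers}

To apply Lemma~\ref{lem:exp} repeatedly, we use faces of several sizes. Thresholds of templates with larger faces will supply the functions $x_\beta$ for templates with smaller faces. Fix $r\ge1$, and set
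$$s=20r,\qquad u=20s,\qquad c=su,\qquad n_\ell=8s\cdot16^{r-\ell}\quad(0\le\ell\le r),\qquad f=3n_0s.$$
Let $I=[f+u-1,f+u]$. A face of \emph{level} $\ell$, for $0\le\ell\le r$, is a face with $f+\ell$ vertices. The level of a branch is the level of its top face. We use two kinds of bags.
\begin{itemize}
\item A \emph{block} has $f+2u+1$ vertices, a top face of level $0$, and no children. Its gain is $(2u+1)(f+u-\lambda)$.
\item A \emph{node} has $f+s$ vertices and at most $2n_0$ children. Each of its faces, including the top one, omits between $s-r$ and $s$ of its vertices. We choose the omitted sets to be pairwise disjoint, which is possible because $f\ge(2n_0+1)s$.
\end{itemize}
On $I$ we have $\lambda-j\ge0.95u$ for $j<f+s$, and $\lambda-j\le u$ for $j\ge f$. Therefore the cost $c_\ell$ of a node whose top face has level $\ell$ satisfies $0.9c\le c_\ell\le c$.

\subsection{Admissible branches}

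Let $J_\ell$ be the interval $[c/(4n_\ell),\,2c/n_\ell]$. All numbers in these intervals are at most $u/4$. Every number in $J_\ell$ is at least twice every number in the earlier intervals.

A branch $T'\subseteq T$ is \emph{visible} from $T$ if no branch $T''$ with $T'\subseteq T''\subseteq T$ has lower level than $T'$. We call $T$ \emph{admissible}, for a given $\lambda\in I$, if every branch $T'\subseteq T$, of level $\ell$ say, has two properties:
\begin{itemize}
\item $g(T')\in J_\ell$, and
\item no level-$\ell$ branch visible from $T'$ has larger gain than $T'$.
\end{itemize}
For an integer $j$, let $h_j(T)$ be the largest gain of a branch of level at most $j$ that is visible from $T$, or zero if there is none. If $T$ is admissible and has level $\ell$, then $h_\ell(T)=g(T)$, and $h_j(T)\le g(T)/2$ for $j<\ell$.

\begin{lemma}
\label{lem:admissible}
If $T$ is admissible and its top face meets $f+j$ classes, then its score is at most $h_j(T)$.
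\end{lemma}

\begin{proof}
Suppose that the top bag of $T$ meets $b$ classes, and let $a=f+j$. If this bag is a block, its score is a convex function of $b$, and $a\le b\le a+2u+1$. So the score is at most $\max\{0,(2u+1)(a+u-\lambda)\}$. This is $g(T)$ when $j=0$ and zero when $j<0$.

Now let the top bag be a node, and assume the lemma for its children. Put $m=f+s-b$. If $m=0$, the score is at most $g(T)=h_j(T)$, so assume that $m>0$. Call a face of the node \emph{live} if it meets at least $f$ classes. A child whose face is not live scores at most zero.

Suppose first that at most two faces, counting the top face, are live. If $b>a$, the score is at most $2(u/4)-0.95u<0$. If $b=a$, the node contributes zero, and no face meets more classes than the top face. Hence at most one child $T'$ has a live face, meeting $f+j'$ classes for some $j'\le j$. The score is then at most $h_{j'}(T')\le h_j(T)$.

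Suppose instead that three faces are live. Define the \emph{excess} of a set of vertices to be its size minus the number of classes it meets. The node has excess $m$, and each live face has excess at most $r$. At most $2m$ vertices of the node share a class with another of its vertices. Omitting such a vertex reduces the excess by at most one, and omitting any other vertex does not reduce it. Since the three omitted sets are disjoint, $3r\ge3m-2m$. Therefore $b-a\ge s-4r=0.8s$, and the node contributes at most $-0.76c$.

Because $m>0$, two vertices of the node share a class, and all but at most two faces contain both of them. So all but at most two children score at most half their gain. The gains of the children sum to at most $c+u/4$, and each is at most $u/4$. The score of $T$ is thus at most $-0.76c+c/2+3u/8<0$.
\end{proof}

\subsection{The recursive construction}

The target for level $\ell+1$ is $\tau_{\ell+1}=c_\ell/n_{\ell+1}$. The target for level $0$ is $\tau_0=\Phi(f)/n_*$, where $n_*$ is the maximum of $n_0\Phi(f)/c$ on $I$, rounded up to an integer. We have $n_*\ge100$, and $\Phi(f)$ varies on $I$ by at most a $1/u$ fraction of its maximum. So for every $\ell$,
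$$0.9c/n_\ell\le\tau_\ell\le c/n_\ell.$$

A \emph{level-$\ell$ template} has its top face and its holes at level $\ell$, and has no faces of lower level. Such a template $T$ is \emph{sound} if $c/(4n_\ell)\le y_T\le\tau_\ell$ and the following holds for every $\lambda\in I$: whenever $X$ is an admissible level-$\ell$ branch with $g(X)\ge y_T$ and $g(T(X))\le2c/n_\ell$, the branch $T(X)$ is admissible. A single hole is sound. If $T$ is sound and $g(X)\ge y_T$, then $g(T(X))\ge g(X)$.

Let $Q$ be a sound level-$(\ell+1)$ template with $\nu$ holes, and put
$$x_Q=\frac{c_{\ell+1}+y_Q}{2n_\ell},\qquad K_Q=2n_\ell n_{\ell+1}\nu.$$
Then $c/(4n_\ell)\le x_Q<\tau_\ell$. For a level-$\ell$ branch $X$, let $B(X)$ be a node with a top face of level $\ell+1$ whose children are $2n_\ell$ copies of $X$. We have
\begin{equation}
\label{eq:inner}
g(B(X))=y_Q+2n_\ell(g(X)-x_Q),\qquad
g(Q(B(X)))=\tau_{\ell+1}+\frac{K_Q}{n_{\ell+1}}(g(X)-x_Q).
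\end{equation}
Form $C_{Q,m}(X)$ by starting from $X$ and, $m$ times, replacing the current branch $Z$ by a node with a top face of level $\ell$ whose children are $Z$ and $n_{\ell+1}$ copies of $Q(B(X))$. Since $n_{\ell+1}\tau_{\ell+1}=c_\ell$, each replacement adds exactly $K_Q(g(X)-x_Q)$ to the gain.

\begin{lemma}
\label{lem:sound}
If $T$ is a sound level-$\ell$ template with $y_T>x_Q$, then $T(C_{Q,m}(\cdot))$ is sound.
\end{lemma}

\begin{proof}
Write $C=C_{Q,m}$. By~\eqref{eq:average}, the new threshold lies between $x_Q$ and $y_T$, so it is in the required range. Let $X$ be admissible, with gain at least the new threshold, and suppose that $g(T(C(X)))\le2c/n_\ell$. Then $g(X)>x_Q$ and $y_T\le g(C(X))\le2c/n_\ell$. Since $T$ is sound, it suffices to show that $C(X)$ is admissible.

We have $K_Q(g(X)-x_Q)\le g(C(X))\le c$, so~\eqref{eq:inner} gives
$$y_Q\le g(B(X))\le g(Q(B(X)))\le2c/n_{\ell+1}.$$
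Hence $g(B(X))\in J_{\ell+1}$. No other branch of level $\ell+1$ is visible from $B(X)$, so $B(X)$ is admissible. Because $Q$ is sound, $Q(B(X))$ is admissible too.

The $m$ branches created by the replacements have increasing gains between $g(X)$ and $g(C(X))$, all in $J_\ell$. Any other level-$\ell$ branch visible from one of them is either an earlier one or is visible from a copy of $X$. In both cases its gain is no larger.
\end{proof}

\begin{lemma}
\label{lem:tower}
The set $\Dens\cap I$ has order type at least $\tow(r)$.
\end{lemma}

\begin{proof}
Suppose that $Q_\beta$, for $1\le\beta\le\alpha$, are sound level-$(\ell+1)$ templates with decreasing thresholds. The functions $x_{Q_\beta}$ also decrease. By Lemmas \ref{lem:exp} and~\ref{lem:sound}, there is a sequence of $\omega^\alpha$ sound level-$\ell$ templates with decreasing thresholds. Starting from a single hole at level $r$, we obtain a sequence of length $\omega$ at level $r-1$. By induction, at each level $\ell<r$ we obtain sequences of every length less than $\tow(r-\ell)$.

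Let $T$ be a sound level-$0$ template and let $X$ be a block. On $I$ the gain of $X$ falls from $2u+1$ to $0$, so it equals $y_T$ at a unique point $\lambda$. At that point $T(X)$ is admissible and has gain $\tau_0$. Attach $n_*$ copies of $T(X)$ to a root bag with $f$ vertices. This graph has gain zero. By Lemma~\ref{lem:admissible}, each copy scores at most $\tau_0$, and scores at most zero if the root meets fewer than $f$ classes. By Lemma~\ref{lem:score} no minor has positive gain, so $\lambda\in\Dens$. Decreasing thresholds give increasing values of $\lambda$.
\end{proof}

\section{Solid and linked sets of edges}
\label{sec:solid}

We now turn to the upper bound. This section and the next concern only finite graphs, which we assume to have no isolated vertices.

For a set $U$ of edges of $G$, let $V(U)$ be the set of their ends. The \emph{boundary} $\partial U$ consists of the vertices of $V(U)$ that also have an edge outside $U$. The \emph{interior} $\Int U$ is the rest of $V(U)$, and the \emph{order} of $U$ is $\kappa(U)=|\partial U|$. The function $\kappa$ is submodular and is unchanged by taking complements.

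A subset $U'\subseteq U$ is \emph{linked in} $U$ if $\kappa(Z)\ge\kappa(U')$ whenever $U'\subseteq Z\subseteq U$. By Menger's theorem, there are then $\kappa(U')$ disjoint paths from $\partial U'$ to $\partial U$ with all their edges in $U\setminus U'$. The relation is transitive: if $U''$ is linked in $U'$, $U'$ is linked in $U$, and $U''\subseteq Z\subseteq U$, then
$$\kappa(Z)\ge\kappa(Z\cap U')+\kappa(Z\cup U')-\kappa(U')\ge\kappa(U'').$$

A nonempty set of edges is \emph{solid} if it is not the disjoint union of two sets of smaller order. A single edge is solid. By repeated splitting, any set of order $j$ can be partitioned into at most $2^j$ solid sets of order at most $j$. We say that $Z$ \emph{splits} $C$ if both $C\cap Z$ and $C\setminus Z$ are nonempty.

\begin{lemma}
\label{lem:uncross}
Let $\mathcal C$ be a family of disjoint solid subsets of $U$, and suppose that $C_0\in\mathcal C$ is not linked in $U$. Then there is a solid set $Z$ with $C_0\subsetneq Z\subseteq U$ and $\kappa(Z)<\kappa(C_0)$ that splits no member of $\mathcal C$.
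\end{lemma}

\begin{proof}
Choose $Z$ of minimum order subject to $C_0\subseteq Z\subseteq U$. If $Z$ splits $C\in\mathcal C$, then $\kappa(C\cap Z)\ge\kappa(C)$ or $\kappa(C\setminus Z)\ge\kappa(C)$. By submodularity and symmetry, the first case gives $\kappa(Z\cup C)\le\kappa(Z)$ and the second gives $\kappa(Z\setminus C)\le\kappa(Z)$. Treating the members one at a time, we may assume that $Z$ splits none of them.

Suppose that $Z$ is the disjoint union of sets $Z_1$ and $Z_2$ of smaller order. Since $C_0$ is solid, we may assume that $\kappa(C_0\cap Z_1)\ge\kappa(C_0)$. Then $\kappa(Z_1\cup C_0)\le\kappa(Z_1)<\kappa(Z)$, contrary to the choice of $Z$.
\end{proof}

A \emph{$j$-partition} of $U$ is a partition into single edges and solid sets of order less than $j$. Let $p_j(U)$ be the smallest number of parts in a $j$-partition, and call a $j$-partition with this many parts \emph{minimum}. In particular, $p_0(U)=|U|$.

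\begin{lemma}
\label{lem:parts}
In a minimum $j$-partition of $U$, every part of order less than $j$ is linked in $U$.
\end{lemma}

\begin{proof}
Otherwise Lemma~\ref{lem:uncross} gives a union of two or more parts that is solid and has order less than $j$. We could merge these parts.
\end{proof}

\begin{lemma}
\label{lem:remove}
Let $U$ have order $j$ and more than one edge. Then $U$ has a proper subset $C$, either a single edge or a solid linked subset of order less than $j$, such that every solid set of order at most $j$ that is linked in $U\setminus C$ is also linked in $U$.
\end{lemma}

\begin{proof}
If no nonempty subset of $U$ has order less than $j$, any single edge will do. Otherwise let $C$ be a maximal solid subset of order less than $j$. By Lemma~\ref{lem:uncross}, $C$ is linked in $U$. Let $U'\subseteq U\setminus C$ be solid, of order at most $j$, and not linked in $U$. Apply Lemma~\ref{lem:uncross} to $\{U',C\}$ to get a solid set $Z\supsetneq U'$ with $\kappa(Z)<\kappa(U')$. By the maximality of $C$, the set $Z$ does not contain $C$. Hence $Z\subseteq U\setminus C$, and $U'$ is not linked in $U\setminus C$.
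\end{proof}

\section{Long grids and flat walls}
\label{sec:walls}

In this section we show that, if $k$ is large enough and $p_k(U)$ is very large, then $U$ contains a long, nearly planar strip.

\subsection{Finding a long grid}

A set $Y$ of vertices is \emph{$k$-connected} if no separation of order $j<k$ has more than $j$ vertices of $Y$ on each side. The following lemma is the necklace theorem with the first and last beads of the necklace discarded.

\begin{lemma}[Geelen and Joeris~{\cite[Theorem~4.1]{GeeJoe}}]
\label{lem:necklace}
For all $k$ and $n$, every graph with a sufficiently large $k$-connected set $Y$ contains the following, for some $t$ and $\ell$ with $2t+\ell\ge k$:
\begin{itemize}
\item disjoint connected subgraphs $B_1,\dots,B_n$, the \emph{beads}, each containing a vertex of $Y$;
\item $\ell$ further vertices, each with a neighbor in every bead;
\item $t$ disjoint paths, each a concatenation of nonempty subpaths of $B_1,\dots,B_n$ in this order.
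\end{itemize}
\end{lemma}

A \emph{column} of a grid minor is the union of the branch sets in one column of the grid.

\begin{lemma}
\label{lem:grid}
For all $h\ge3$ and $w$, all sufficiently large $k$, and all $i$ and $N$, there exists $n$ with the following property. Let $G$ have no $K_h$ minor, and let $U\subseteq E(G)$ satisfy $\kappa(U)\le i$ and $p_k(U)>n$. Then $G[\Int U]$ has a grid minor with $w$ rows and $N$ columns such that, for every $Z\subseteq U$ of order less than $k$, the set $V(Z)$ meets at most $2k$ columns.
\end{lemma}

\begin{proof}
Form a graph $G'$ on $V(U)$ from the edges of $U$ by making $\partial U$ a clique. Choose $Y\supseteq\partial U$ as small as possible subject to every component of $G'-Y$ having fewer than $k$ neighbors. We claim that
\begin{equation}
\label{eq:core}
|X'\cap Y|\le|X\cap X'|\quad\text{for every separation $(X,X')$ of $G'$ of order $<k$ with $\partial U\subseteq X$.}
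\end{equation}
Otherwise, take a counterexample of minimum order. By Menger's theorem and this minimality, $G'[X']$ contains disjoint paths from all the vertices of $X\cap X'$ to $Y$. The set $Y'=(Y\setminus X')\cup(X\cap X')$ contains $\partial U$ and is smaller than $Y$. A component of $G'-Y'$ inside $X'$ has all its neighbors in $X\cap X'$. Any other component $J'$ lies in a component $J$ of $G'-Y$. Each neighbor of $J'$ outside $X'$ is a neighbor of $J$, and each neighbor in $X\cap X'$ starts one of the disjoint paths, which must contain a neighbor of $J$ in $X'$. So $J'$ has no more neighbors than $J$. This contradicts the choice of $Y$ and proves~\eqref{eq:core}.

Since $\partial U$ is a clique, \eqref{eq:core} shows that $Y$ is $k$-connected in $G'$. Group the components of $G'-Y$ by their neighborhoods. The edges meeting each group form a set of order less than $k$, so $p_k(U)\le|Y|^2+2^{|Y|+k}$. Thus $Y$ is large when $n$ is large, and Lemma~\ref{lem:necklace} gives as many beads as we wish. At most $i$ beads meet $\partial U$. Keep a long run of consecutive beads that avoid $\partial U$; all edges incident to these beads belong to $G$.

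The graph $K_{h,h}$ has a $K_h$ minor, so $\ell<h$ and $t>(k-h)/2$. Partition each bead into $t$ connected sets, one containing each of its $t$ subpaths. The adjacencies between these sets define a connected graph on the $t$ paths, from which we choose a spanning tree. Select $\max(N,h)$ beads that give the same tree. If this tree had $h$ leaves we would get a $K_{h,h}$ minor, with the paths at these leaves on one side and the non-leaf parts of the selected beads on the other. So, if $k$ is large enough in terms of $h$ and $w$, the tree contains a path on $w$ vertices. The corresponding $w$ paths are the rows of a grid minor. By enlarging its branch sets, we can make each column contain a whole selected bead, and hence a vertex of $Y$.

Finally, let $Z\subseteq U$ have order less than $k$. Applying~\eqref{eq:core} to $(V(U)\setminus\Int Z,\,V(Z))$ shows that $V(Z)$ contains fewer than $k$ vertices of $Y$. A column that meets $V(Z)$ either meets $\partial Z$ or lies in $\Int Z$ and contains one of these vertices.
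\end{proof}

\subsection{Pinches}

A \emph{$w$-wall} is a subdivision of the graph obtained from a grid with $w$ rows and $2w$ columns by deleting alternate vertical edges in a brick pattern, and then deleting the vertices of degree one. It has $w$ horizontal paths, $w$ vertical paths, an outer cycle, and four corners. The horizontal and vertical paths of a \emph{subwall} are subpaths of those of the wall. We need the following consequence of the flat wall theorem.

\begin{lemma}[{\cite{GM13}; \cite[Theorem~1.5]{KawThoWol}}]
\label{lem:flat}
For every $h$ there exist $a$ and $w$ with the following property. If $G$ has no $K_h$ minor, then for every $w$-wall in $G$ there are a set $A$ of at most $a$ vertices and a $5$-subwall disjoint from $A$ such that the graph $H$ defined below has no two disjoint paths joining the two pairs of opposite corners. Here $H$ is the union of the outer cycle $D$ of the subwall, the components of $G-A-V(D)$ that meet the subwall, and the edges joining these components to $D$.
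\end{lemma}

\begin{lemma}[Two paths theorem~{\cite{Sey,Tho}; see \cite[Theorem~1.3]{KawThoWol}}]
\label{lem:two}
Let $\Gamma$ be a graph with four terminals $t_1,t_2,t_3,t_4$. Suppose that
\begin{enumerate}
\item[(i)] no set of at most three vertices separates a vertex outside the set from the terminals, and
\item[(ii)] every path from $t_1$ to $t_3$ meets every path from $t_2$ to $t_4$.
\end{enumerate}
Then $\Gamma$ can be drawn in a disk, without crossings, with $t_1,t_2,t_3,t_4$ on the boundary in this order.
\end{lemma}

A \emph{pinch} is a triple $\pi=(u,v,K)$, where $u$ and $v$ are distinct vertices outside the vertex set $K$ that are joined by a path with all its inner vertices in $K$. Deleting $K$ and identifying $u$ with $v$ produces a proper minor. It has lost $n(\pi)=|K|+1$ vertices and $m(\pi)=|E(K)|+d(\pi)$ edges. Here $E(K)$ is the set of edges with an end in $K$, and $d(\pi)$ is the number of common neighbors of $u$ and $v$ outside $K$, plus one if $u$ and $v$ are adjacent. We write $N(K)$ for the set of neighbors of $K$ outside $K$.

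The next lemma assembles the losses of many pinches into a single minor.

\begin{lemma}
\label{lem:pinch}
For every $h\ge3$ there exists $k\ge3$ such that, for all $i$ and $q$, there exists $n$ with the following property. Let $G$ have no $K_h$ minor, and let $U\subseteq E(G)$ satisfy $\kappa(U)\le i$ and $p_k(U)>n$. Then $G$ has a family $\Pi$ of pinches such that:
\begin{enumerate}
\item[(a)] some minor of $G$ has at most $k+\sum_{\pi\in\Pi}n(\pi)$ vertices and at least $\sum_{\pi\in\Pi}m(\pi)$ edges;
\item[(b)] at least $q$ members $\pi=(u,v,K)$ of $\Pi$ have $d(\pi)<k$, $|N(K)|<k$, and $E(K)$ linked in $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $a$ and $w$ from Lemma~\ref{lem:flat}, and take $k\ge a+5$ large enough for Lemma~\ref{lem:grid}. Let $M$ be an odd number with $(M-1)/2>q+a+3+i+3ak+k$. Choose $n$ so that Lemma~\ref{lem:grid} gives a grid minor with $w$ rows and $2wM$ columns.

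\medskip\noindent\emph{The wall.}
Choose a path along each row of the grid minor. For each $\rho+j$ odd, join rows $\rho$ and $\rho+1$ by a rung inside their two branch sets in column $j$. Any two consecutive columns then contain a \emph{zigzag}, a path that crosses all the rows. The rows and the rungs in columns $M,2M,\dots,2wM$ contain a $w$-wall. Apply Lemma~\ref{lem:flat} to it, obtaining $A$, $D$, and $H$.

Partition $D$ into a top, right, bottom, and left arc, by assigning each corner to the side that follows it. Each arc meets at least $M-1>2k$ columns. Contract the four arcs to terminals $t_1,t_2,t_3,t_4$, and call the resulting graph $H'$. It satisfies condition~(ii) of Lemma~\ref{lem:two}. The three inner horizontal paths of the subwall give three internally disjoint paths from $t_2$ to $t_4$ that avoid $t_1$ and $t_3$. There are $M-1$ consecutive columns strictly between the second and third vertical paths of the subwall. They contain $(M-1)/2$ zigzags in disjoint pairs of columns. All but at most $a$ of these avoid $A$, and give paths in $H'$ from $t_1$ to $t_3$ that avoid $t_2$ and $t_4$.

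\medskip\noindent\emph{A planar reduction.}
Let $S$ be a minimal set of vertices of $H'$, containing the terminals, such that each component of $H'-S$ has at most three neighbors. Call these components \emph{cells}. Let $\Gamma$ be the graph on $S$ in which two vertices are adjacent if they are adjacent in $H'$ or are neighbors of the same cell. The vertices of $S$ along a path of $H'$ form a path of $\Gamma$. Conversely, disjoint paths of $\Gamma$ lift to disjoint connected subgraphs of $H'$, since two disjoint paths cannot both need the same cell. So $\Gamma$ satisfies~(ii). It also satisfies~(i), since vertices cut off by at most three others could be removed from $S$. By Lemma~\ref{lem:two} we can draw $\Gamma$ in a disk. By~(i), every triangle of $\Gamma$ bounds a face.

\medskip\noindent\emph{A path through the middle.}
Consider the induced paths $P$ from $t_2$ to $t_4$ in $\Gamma-\{t_1,t_3\}$ with no inner vertex adjacent to $t_1$ or $t_3$. Such a path exists, because we can shorten the middle one of our three internally disjoint paths. Let $X_1$ and $X_3$ be the components of $\Gamma-P$ containing $t_1$ and $t_3$. They lie on opposite sides of $P$. Choose $P$ to maximize $|X_1|+|X_3|$.

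We claim that $\Gamma-P$ has no other component. Call a vertex of $P$ \emph{exposed} if it is an end of $P$ or has a neighbor in $X_1\cup X_3$. If another component had neighbors on $P$ strictly before and strictly after an exposed vertex, we could reroute $P$ through this component and shorten the result to an induced path. This would increase $|X_1|+|X_3|$. So each other component has all its neighbors on a subpath between two consecutive exposed vertices. As $P$ is induced, those two vertices separate it from the terminals, contrary to~(i). This proves the claim. Since triangles bound faces, the ends of each edge of $P$ have at most one common neighbor in $X_1$, at most one in $X_3$, and no others in $\Gamma$.

\medskip\noindent\emph{The pinches.}
Remove the first two and last two vertices of $P$, leaving a path $P^\circ$ with no vertex adjacent to a terminal. For each edge $uv$ of $P^\circ$, with $u$ before $v$, let $K$ be the union of the cells adjacent to both $u$ and $v$. Then $(u,v,K)$ is a pinch of $G$. Let $\Pi$ consist of these pinches. Their sets $K$ are disjoint, because $P$ is induced. Apart from $u$ and $v$, every vertex of $N(K)$ lies in $A$ or is a common neighbor of $u$ and $v$ in $\Gamma$. The same holds for the common neighbors of $u$ and $v$ in $G-K$. Hence $|N(K)|\le a+4<k$ and $d(u,v,K)\le a+3<k$.

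Expand $t_1$ back into its arc, and add to $X_1$ all cells with at least two neighbors in $X_1$. This gives a connected subgraph of $G$. Do the same for $X_3$. The two subgraphs are disjoint from each other, from $A$, from $P$, and from all the sets $K$. Contract each to a vertex, and delete everything except these two vertices, $A$, $P^\circ$, and the sets $K$. The resulting minor has at most $a+3+\sum n(\pi)$ vertices. For each pinch $(u,v,K)$ it retains the edges of $E(K)$, the edge $uv$ if there is one, and the edges from $v$ to the common neighbors of $u$ and $v$ outside $K$. These edges remain distinct, within each pinch and between pinches. This proves~(a).

\medskip\noindent\emph{Many pinches are linked.}
By~(ii), each zigzag path from $t_1$ to $t_3$ contains an inner vertex of $P$. So we can \emph{mark} at least $(M-1)/2-a-3$ pinches whose vertices $u$ lie in distinct columns, and in particular in $\Int U$. Discard the at most $i$ marked pinches for which $K$ meets $\partial U$. For the others, each cell of $K$ is adjacent to $u$ and avoids $\partial U$, so $K\subseteq\Int U$ and $E(K)\subseteq U$.

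Call $z\in A$ \emph{hidden} if $z\in\Int Z$ for some $Z\subseteq U$ of order less than $k$, and fix one such $Z$ for each hidden $z$. If $z\in N(K)$, then some cell of $K$ meets $V(Z)$, so either $K$ meets $\partial Z$ or $u\in V(Z)$. By Lemma~\ref{lem:grid}, this happens for at most $k+2k$ marked pinches. Discard all marked pinches for which $N(K)$ contains a hidden vertex. At least $q$ remain.

Let $(u,v,K)$ be one of them, and suppose that $E(K)\subseteq Z\subseteq U$ with $\kappa(Z)<\kappa(E(K))\le|N(K)|$. We have $N(K)\subseteq V(Z)$. No vertex of $N(K)\cap A$ is hidden, so all of them are in $\partial Z$. Therefore
$$|\partial Z\setminus A|<|N(K)\setminus A|\le4.$$
By~(i) and Menger's theorem, $\Gamma$ contains disjoint paths from all the vertices of $N(K)\setminus A$ to terminals. These lift to disjoint connected subgraphs of $G-A$, each containing a vertex of $V(Z)$ and a whole arc of $D$. One of them avoids $\partial Z$ and so lies in $\Int Z$. Then $V(Z)$ meets more than $2k$ columns, a contradiction. This proves~(b).
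\end{proof}

\section{Obstructions have bounded size}
\label{sec:obstructions}

Fix a positive integer $\Delta$ and a real number $\lambda\in[0,\Delta]$. An \emph{obstruction} is a graph of positive gain none of whose proper minors has positive gain. It has no isolated vertices, and its gain is at most one, as we see by deleting an edge. It has no $K_h$ minor for $h=2\Delta+3$, because $K_{h-1}$ has positive gain. Let $k$ be given by Lemma~\ref{lem:pinch} for this $h$. Note that $k$ depends only on $\Delta$.

\subsection{Gains of sets of edges}

For a set $U$ of edges, let $g(U)$ be the number of edges with an end in $\Int U$, minus $\lambda|\Int U|$. Define the \emph{loss} of a pinch $\pi$ to be $m(\pi)-\lambda n(\pi)$.

\begin{lemma}
\label{lem:gains}
In an obstruction, every pinch has positive loss, and $0\le g(U)\le\lambda\kappa(U)+1$ for every set $U$ of edges. If $U'$ is linked in $U$, then $g(U')\le g(U)$, with equality only if $\Int U'=\Int U$.
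\end{lemma}

\begin{proof}
A pinch produces a proper minor, which has smaller gain. Suppose that $U'$ is linked in $U$. If the two interiors are equal, so are the gains. Otherwise, contract disjoint paths from $\partial U'$ to $\partial U$, and delete the remaining vertices of $\Int U\setminus\Int U'$. This gives a proper minor whose gain exceeds that of the obstruction by at least $g(U')-g(U)$. So $g(U')<g(U)$. Taking $U'=\emptyset$ shows that $g(U)\ge0$. Finally, the subgraph formed by $U$ has gain at least $g(U)-\lambda\kappa(U)$ and at most one.
\end{proof}

Gains are additive up to a bounded correction. If $U$ is partitioned into sets $U_1,\dots,U_n$ of order at most $j$, then
\begin{equation}
\label{eq:additive}
g(U)=\sum_{i=1}^n g(U_i)+x-\lambda y\qquad\text{for integers } 0\le x\le nj^2,\ 0\le y\le nj.
\end{equation}
Indeed, a vertex counted by $g(U)$ but by no $g(U_i)$ lies in some $\partial U_i$, and an edge of this kind has both ends in some $\partial U_i$.

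For $W\subseteq\mathbb Z+\lambda\mathbb Z$, let $W^{[n]}$ be the set of sums of at most $n$ terms from $W\cup\{\pm1,\pm\lambda\}$. The gain of a single edge belongs to $W^{[3]}$. We call $W$ \emph{well-ordered} if it contains no infinite strictly decreasing sequence. In that case, for every real $\theta$, some interval $(\theta,\theta+\delta)$ with $\delta>0$ is disjoint from $W$.

\begin{lemma}
\label{lem:sums}
If $W$ is well-ordered, then so is $W^{[n]}$.
\end{lemma}

\begin{proof}
Given an infinite decreasing sequence in $W^{[n]}$, write each member as a sum of exactly $n$ terms, allowing zeros. Color each pair of members by the first position in which the later member has the smaller term. By Ramsey's theorem some position contains an infinite decreasing sequence, which is impossible.
\end{proof}

\subsection{Induction on the order of separations}

Call a set $U$ of edges of an obstruction \emph{$(j,W)$-tame} if every solid set of order less than $j$ that is linked in $U$ has its gain in $W$. Linked subsets of a tame set are tame. By Lemma~\ref{lem:parts} and~\eqref{eq:additive},
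\begin{equation}
\label{eq:tame}
\text{if $U$ is $(j,W)$-tame and $p_j(U)\le n$, then $g(U)\in W^{[n']}$,}
\end{equation}
where $n'$ depends only on $j$ and $n$. We prove the following statement for $j=k,k-1,\dots,0$ in turn.

\begin{quote}
$(P_j)$ For every well-ordered $W\subseteq\mathbb Z+\lambda\mathbb Z$ and every $i$, the function $p_j$ is bounded on the $(j,W)$-tame sets of order at most $i$. The bound is uniform over all obstructions.
\end{quote}

\begin{lemma}
\label{lem:top}
The statement $(P_k)$ holds.
\end{lemma}

\begin{proof}
Let $U$ be $(k,W)$-tame, and let $\pi=(u,v,K)$ be a pinch as in Lemma~\ref{lem:pinch}(b). The set $F=E(K)$ is linked in $U$, so it is tame. It has order less than $k$, so $p_k(F)\le2^k$. The loss of $\pi$ is
$$g(F)+\lambda|\Int F\setminus K|+d(\pi)-\lambda,$$
and $\Int F\setminus K\subseteq N(K)$. By~\eqref{eq:tame}, the loss belongs to $W^{[n']}$ for some $n'$ depending only on $k$. By Lemma~\ref{lem:sums}, this set misses an interval $(0,\delta)$. The loss is positive, so it is at least $\delta$.

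Choose $q$ with $q\delta>\lambda k+1$, and take $n$ from Lemma~\ref{lem:pinch}. Suppose that $\kappa(U)\le i$ and $p_k(U)>n$. All pinches in $\Pi$ have positive loss, and $q$ of them have loss at least $\delta$. The minor in Lemma~\ref{lem:pinch}(a) therefore has gain at least $q\delta-\lambda k>1$, which is impossible.
\end{proof}

\begin{lemma}
\label{lem:step}
The statement $(P_{j+1})$ implies $(P_j)$.
\end{lemma}

\begin{proof}
Let $W$ be well-ordered, and let $\UU$ be the collection of nonempty $(j,W)$-tame sets of order exactly $j$, in all obstructions. We first show that $p_j$ is bounded on $\UU$. Suppose not. Let $\theta$ be the supremum of the numbers $x$ such that $p_j$ is bounded on the members of $\UU$ with gain at most $x$. By Lemma~\ref{lem:gains}, $0\le\theta\le\lambda j+1$. Put
$$W'=W\cup\{g(U)\mid U\in\UU,\ g(U)\le\theta\}.$$
This set is well-ordered. For, a decreasing sequence in the second part of the union is eventually below some $x<\theta$, and by~\eqref{eq:tame} it then lies in a single set $W^{[n]}$, contrary to Lemma~\ref{lem:sums}.

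Call $U\in\UU$ \emph{low} if every solid proper subset of order $j$ that is linked in $U$ has gain at most $\theta$. Let $U$ be low, with more than one edge, and take $C$ from Lemma~\ref{lem:remove}. Then $U\setminus C$ is $(j+1,W')$-tame and has order at most $2j+2$. By $(P_{j+1})$, it has a minimum $(j+1)$-partition of bounded size. Add $C$ to this partition and apply Lemmas \ref{lem:parts} and~\ref{lem:remove}. We conclude that there is a constant $n_1$ such that every low $U$ has a partition into at most $n_1$ parts, each of which is a single edge or a solid proper linked subset of order at most $j$. Fix such a partition for each low set.

The parts other than single edges have gains in $W'$. By~\eqref{eq:additive} there is a constant $n_2$ such that $W'^{[n_2]}$ contains $g(U)$, and also contains $g(U)-g(U_1)$ for each part $U_1$. Choose $\delta>0$ so that $W'^{[n_2]}$ misses both $(0,\delta)$ and $(\theta,\theta+\delta)$.

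Every $U\in\UU$ with $g(U)<\theta+\delta$ is low and has gain at most $\theta$. This follows by induction on $|U|$. The proper linked subsets of order $j$ that we must check belong to $\UU$ and, by Lemma~\ref{lem:gains}, have gain less than $\theta+\delta$. So their gains are at most $\theta$, and $U$ is low. Then $g(U)\in W'^{[n_2]}$, which forces $g(U)\le\theta$.

Partition such a set $U$, and recursively partition every part of order $j$ that has more than one edge. In passing from a set to such a part, either the gain drops by at least $\delta$, or the interior is unchanged and an edge with both ends on the boundary is lost. Along any chain of parts, the first event happens at most $\theta/\delta$ times, and the second happens at most $j^2$ times in a row. So the recursion has bounded depth, and it ends in a $j$-partition of bounded size. Thus $p_j$ is bounded on the members of $\UU$ with gain less than $\theta+\delta$, contrary to the definition of $\theta$.

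We have shown that $p_j$ is bounded on $\UU$. By~\eqref{eq:tame}, there is an $n\ge1$ such that all members of $\UU$ have gains in $W^{[n]}$. Every $(j,W)$-tame set $U$ is therefore $(j+1,W^{[n]})$-tame. If $U$ has order at most $i$, then $(P_{j+1})$ bounds $p_{j+1}(U)$. In a minimum $(j+1)$-partition of $U$, the parts of order $j$ belong to $\UU$ by Lemma~\ref{lem:parts}. Refining these parts gives a $j$-partition of bounded size.
\end{proof}

\begin{corollary}
\label{cor:wo}
The set $\Dens\cap[0,\Delta]$ contains no infinite decreasing sequence.
\end{corollary}

\begin{proof}
Suppose that such a sequence exists, and let $\lambda$ be its limit. The whole edge set of an obstruction has order zero and is $(0,\emptyset)$-tame. By $(P_0)$, there are only finitely many obstructions. All have density greater than $\lambda$, so all have density at least $\lambda+\delta$ for some $\delta>0$. A density-minimal graph of density greater than $\lambda$ has an obstruction as a minor, so its density is also at least $\lambda+\delta$. This contradicts the choice of $\lambda$.
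\end{proof}

\subsection{From the proof to an ordinal bound}

Corollary~\ref{cor:wo} is due to Eppstein~\cite{Epp}, who derived it from the Robertson--Seymour theorem. What matters here is the strength of the proof just given.

The system $\ACA$ is a theory of natural numbers and sets of natural numbers~\cite{Sim}. It allows sets to be formed, and induction to be used, for \emph{arithmetical} conditions. These may mention given sets, but may quantify only over natural numbers, or equivalently over finite objects.

\begin{lemma}[Gentzen~\cite{Gen}, Kreisel; see {\cite{Poh} and \cite[Section~2]{Rat}}]
\label{lem:gentzen}
Let $\prec$ be a primitive recursive linear order on a set of natural numbers. Suppose that $\ACA$, together with finitely many true sentences of first-order arithmetic, proves that $\prec$ has no infinite decreasing sequence. Then $\prec$ is a well-order of type less than $\varepsilon_0$.
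\end{lemma}

The added sentences need not be provable in $\ACA$. Each has a cut-free infinitary derivation of finite height, and so has no effect on Gentzen's bound.

\begin{lemma}
\label{lem:upper}
For every positive integer $\Delta$, the order type of $\Dens\cap[0,\Delta]$ is less than $\varepsilon_0$.
\end{lemma}

\begin{proof}
Encode graphs by natural numbers. Represent each member of $\Dens\cap[0,\Delta]$ by the density-minimal graph of that density with the smallest code, and order these codes by density. The set of codes and its order are primitive recursive. We check that the proof of Corollary~\ref{cor:wo} meets the hypothesis of Lemma~\ref{lem:gentzen}.

The integers $\Delta$, $h$, and $k$ are fixed. The facts in Section~\ref{sec:solid}, Lemma~\ref{lem:pinch} for this $h$ and $k$, and the constructions and counts behind Lemma~\ref{lem:gains} and~\eqref{eq:additive} concern only finite graphs and integers. They are true sentences of first-order arithmetic, and we take them as axioms. The remaining steps are as follows.
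\begin{itemize}
\item A bounded monotone sequence of rationals has a real limit $\lambda$, provably in $\ACA$~\cite[Section~III.2]{Sim}. We represent subsets of $\mathbb Z+\lambda\mathbb Z$ by sets of pairs of integers. Comparing two such numbers, and being an obstruction, are arithmetical in $\lambda$.
\item The sets $W^{[n]}$, $\UU$, and $W'$ are defined arithmetically from $\lambda$ and $W$. The number $\theta$ is the supremum of an arithmetically defined bounded set of rationals. So all of these exist in $\ACA$.
\item If a set $W$ meets every interval $(\theta,\theta+\delta)$, a decreasing sequence in $W$ can be defined arithmetically. Lemma~\ref{lem:sums} uses a single application of Ramsey's theorem for pairs with finitely many colors, which is provable in $\ACA$~\cite[Section~III.7]{Sim}.
\item The inductions inside Lemma~\ref{lem:step}, on $|U|$ and on the depth of the recursion, are on arithmetical statements.
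\end{itemize}
The statement $(P_j)$ quantifies over sets $W$, so $\ACA$ does not allow induction on $j$. But $k$ is fixed, so none is needed: we write out the proof of Lemma~\ref{lem:top}, followed by $k$ copies of the proof of Lemma~\ref{lem:step}. Lemma~\ref{lem:gentzen} now applies.
\end{proof}

\section{Main results}

\begin{theorem}
\label{thm:cluster}
The number $5/2$ is an order-$3$ cluster point of $\Lim$, and $7/2$ is a cluster point of every finite order. The integer $i$ is the smallest order-$i$ cluster point if and only if $i\le2$.
\end{theorem}

\begin{proof}
By induction on $i$, the supremum of a bounded increasing sequence of length $\omega^i$ in the closed set $\Lim$ is an order-$i$ cluster point. By Lemma~\ref{lem:small}, there are order-$2$ cluster points arbitrarily close to $5/2$ from below, and order-$i$ cluster points arbitrarily close to $7/2$ from below for every $i$. This proves the first sentence, and shows that $i$ is not the smallest order-$i$ cluster point when $i\ge3$. The cases $i=1$ and $i=2$ follow from the known description of $\Lim\cap[0,2]$~\cite{Epp,McDPrz}.
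\end{proof}

\begin{theorem}
\label{thm:main}
The set $\Lim$ of limiting densities of minor-closed graph families has order type exactly $\varepsilon_0$, as does the set $\Dens$ of densities of density-minimal graphs. Every bounded part of $\Lim$ has order type less than $\varepsilon_0$, and order type $\tow(r)$ is reached by density $O(r^216^r)$.
\end{theorem}

\begin{proof}
The interval $I$ in Lemma~\ref{lem:tower} ends at $f+u=O(r^216^r)$. Since $\Dens\subseteq\Lim$, that lemma proves the last claim, and shows that both sets have order type at least $\varepsilon_0$.

For the upper bound, fix $\Delta$ and let $\alpha$ be the order type of $\Dens\cap[0,\Delta]$. By Lemma~\ref{lem:upper}, $\alpha<\varepsilon_0$. Map each $x\in\Lim\cap[0,\Delta)$ to the order type of $\Dens\cap[0,x)$. This map is weakly increasing and its values are at most $\alpha$. It takes no value three times: if $x<y<z$ belong to $\Lim$, then $(x,z)$ contains a point of $\Dens$, because $\Lim$ is the closure of $\Dens$. So $\Lim\cap[0,\Delta)$ has order type at most $2\cdot(\alpha+1)<\varepsilon_0$. Every proper initial segment of $\Lim$ or of $\Dens$ is bounded, so neither set has order type greater than $\varepsilon_0$.
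\end{proof}

\section{Conclusions}

We have determined the order type of the set of limiting densities. By Theorem~\ref{thm:main} and Lemma~\ref{lem:gentzen}, the well-ordering of all of $\Dens$ cannot be proved in $\ACA$, even with the help of true arithmetical sentences, although with that help it can be proved for each bounded part. Several questions remain open.
\begin{itemize}
\item How tall a tower is needed to bound the order type of $\Lim\cap[0,\Delta]$? Our construction requires height $\Omega(\log\Delta)$. We have not extracted an explicit height from the upper bound proof.
\item What is the smallest number that is a cluster point of every finite order? It is greater than $2$ and at most $7/2$.
\item Can the upper bound be proved by assigning ordinals directly to density-minimal graphs, without using proof theory?
\item Is $\Lim=\Dens$? This question of Eppstein is not settled by our results, which show only that the two sets have the same order type.
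\end{itemize}

\raggedright
\end{document}
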